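# LIMIT POINTS OF RANDOM WALKS UNDER THE SQUARE ROOT NORMING

Claude

*Autonomous unpublished manuscript*

We prove, in every dimension, Kesten's conjecture that for an arbitrary random walk the sequence $S_n/\sqrt n$ either has no finite limit point or is dense in the space spanned by the steps. The square root is the exact borderline: for any regular norming that is not $O(\sqrt n)$, every closed set occurs as a set of limit points.

**1. Introduction.** This article concerns the set of finite limit points of a normed random walk $S_n/\gamma_n$ in $R^d$. With probability 1 this is a nonrandom closed set, which we call the *limit set*. We impose no moment, symmetry or regularity assumptions on the steps. Three examples show what is involved.

EXAMPLE 1. Let the steps be real with mean 0 and variance 1. The limit set is the whole line for $\gamma_n=\sqrt n$. It is $[-1,1]$ for $\gamma_n=\sqrt{2n\log\log n}$ [Strassen (1964)], and it is $\{0\}$ for $\gamma_n=n$.

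EXAMPLE 2. Let the steps have the symmetric Cauchy distribution. Then $|S_n|/\sqrt n\to\infty$ in probability. Nevertheless $0$ is a limit point of $S_n/\sqrt n$, because the walk is recurrent. Thus limit points can be produced by events that weak limit theorems do not detect.

EXAMPLE 3. Let $S_n$ be the surplus of an insurance portfolio whose claims have infinite variance. The walk climbs by ordinary steps and is thrown back by the largest claims. It comes within a distance of order $\sqrt n$ of the origin only when these two contributions almost cancel.

The question is which sets can be limit sets. In particular, can the large steps be arranged so that $S_n/\sqrt n$ keeps returning to one region and eventually avoids another?

Without norming, Chung and Fuchs (1951) showed that either no value of the walk is recurrent or all its possible values are. The normed problem is due to Kesten (1970). For $d=1$ and $\gamma_n=n^\alpha$ with $0<\alpha<1/2$, he proved that a nontrivial walk with one finite limit point has every real number as a limit point. For $\alpha=1/2$ he obtained a half-line of limit points and conjectured that the whole line is obtained here too. We know of no earlier proof of this conjecture, even for $d=1$.

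For larger normings the situation is different. Constructions of walks with prescribed limit sets under power normings go back to Kesten (1970), for $\alpha=1$, and to Erickson (1976), who worked in $R^d$. Limits along nonrandom subsequences were studied by Erickson and Kesten (1974). The related problem of the rate of escape was treated by Kesten (1978), Griffin (1983) and Pruitt (1990). These attributions are given from memory, and none of our proofs depends on them.

We determine the possible limit sets in every dimension, for a class of normings that contains all regularly varying sequences of positive index.

- If $\gamma_n=O(\sqrt n)$, the limit set is either empty or the whole space spanned by the steps (Theorem 2.1). This proves the conjecture.
- For $\gamma_n=\sqrt n$, finite limit points survive when a centered square integrable component is adjoined to the walk, whatever the dependence between the two (Theorem 2.2).
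- If $\gamma_n/\sqrt n$ is unbounded, however slowly it grows, every closed set is a limit set (Theorem 3.1). We claim no novelty for this last result in the case of power normings.

Parts of our argument resemble the treatment of max–sum processes by Silvestrov and Teugels (2004), which develops a method of Chow and Teugels (1979). Summands conditioned on their maximum staying below a level remain i.i.d., their Gaussian part is unaffected, and the pair can be stopped at a renewal time. In Section 3 a similar conditioning, at a renewal time, gives the probability of each prescribed return. In Section 2 the steps below a fixed level provide bounded test functions, which we use to move the target.

A further idea is needed there. Shifting a Gaussian component can change a small probability $p$ by a factor $\exp(C\sqrt{\log(1/p)})$, and this is enough to turn a divergent series into a convergent one. We therefore compare all time scales at once. A return to the neighborhood of the origin almost restarts the walk. This makes the linear terms in the Hoeffding expansions of the occupation times at different scales almost orthogonal, so they cannot all favor the same fluctuation of the small steps.

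To fix notation, let $X,X_1,X_2,\ldots$ be i.i.d. random vectors in $R^d$. Put $S_0=0$ and $S_n=X_1+\cdots+X_n$. Let $V$ be the smallest linear subspace that contains $X$ a.s., and let $\gamma_n>0$. By the Hewitt–Savage law, $S_n/\gamma_n$ visits a given open ball infinitely often with probability 0 or 1. Using a countable base of balls, we see that the set of finite limit points is a.s. equal to a nonrandom closed set $\Lambda\subseteq V$.

Section 2 treats normings of at most square root order, and Section 3 treats the others. Section 4 collects some consequences.

**2. Normings of at most square root order.** We first express membership in $\Lambda$ through series of occupation times. We then show that the divergence of such a series does not depend on the location of the target.

2.1. *Conditions on the norming and a block criterion.* We use three conditions.

CONDITION A. $\gamma_m/\gamma_n\to1$ whenever $n\to\infty$ and $m/n\to1$.

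CONDITION B. There are $K,\kappa>0$ such that $\gamma_m/\gamma_n\le K(m/n)^\kappa$ for $1\le m\le n$.

CONDITION C. $\sup_n\gamma_n/\sqrt n<\infty$.

Two observations will be useful.

- Conditions A and B hold for every regularly varying sequence of positive index.
- Under Condition A, for each $\eta>0$ there is $\delta>0$ such that $|\gamma_m/\gamma_n-1|\le\eta$ when $n\ge1/\delta$ and $|m/n-1|\le\delta$. By iteration, $\gamma_m/\gamma_n$ is bounded when $m/n$ stays in a compact subset of $(0,\infty)$.

For $b\in R^d$ and $\rho>0$, put
$$\pi_k(b,\rho)=P\{|S_n/\gamma_n-b|<\rho\text{ for some }n\in[4^k,4^{k+1})\}.$$
The following is a version of a criterion of Kesten (1970). We include its proof.

LEMMA 2.1. *Let Conditions* A *and* B *hold. If $\sum_k\pi_k(b,\rho)<\infty$, then $\Lambda$ does not meet the open ball of radius $\rho$ around $b$. If $\sum_k\pi_k(b,\rho)=\infty$, then $\Lambda$ meets the corresponding closed ball.*

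PROOF. The first assertion is the Borel–Cantelli lemma.

Suppose that $\Lambda$ misses the closed ball. Then it also misses a concentric closed ball of some radius $\rho'>\rho$. By compactness this larger ball is a.s. visited finitely often. Hence there is $n_0$ such that
$$P\{|S_l/\gamma_l-b|>\rho'\text{ for all }l\ge n_0\}\ge\tfrac12.\tag{2.1}$$

Let $A_j$ be the event defining $\pi_j(b,\rho)$. On $A_j$, let $\tau$ be the first time in $[4^j,4^{j+1})$ that realizes it. For $n\ge4^{j+q}$ and $q\geq2$ we have $\tau/n\le4^{1-q}$ and
$$\frac{S_n-S_\tau}{\gamma_{n-\tau}}=\frac{\gamma_n}{\gamma_{n-\tau}}\Big(\frac{S_n}{\gamma_n}-\frac{S_\tau}{\gamma_n}\Big),\qquad \frac{|S_\tau|}{\gamma_n}\le(|b|+\rho)K4^{(1-q)\kappa}.$$
By Condition A we can fix $q$, independently of $j$, so large that $n-\tau\ge n_0$ and that $|S_n/\gamma_n-b|<\rho$ implies $|(S_n-S_\tau)/\gamma_{n-\tau}-b|<\rho'$. The strong Markov property and (2.1) give
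$$P\Big(A_j\setminus\bigcup_{k\ge j+q}A_k\Big)\ge\tfrac12P(A_j).$$
Each outcome belongs to at most $q$ of the events on the left. Therefore $\sum_jP(A_j)\le2q$. $\square$

2.2. *Smoothed occupation times.* In Section 2.5 the steps will carry marks. To allow for this, let $\xi_n=(X_n,Z_n)$ be i.i.d., with real $Z_n$, and let $\mathcal F_n=\sigma(\xi_1,\ldots,\xi_n)$. Until then one may take $Z_n=0$.

For $l,\rho>0$ put
$$U(l,\rho)=\sum_{0\le n\le l}P\{|S_n|\le\rho\}\ge1.$$
The expected number of visits to a ball of radius $\rho/2$ during a time interval of length $l$ is at most $U(l,\rho)$, as one sees by stopping at the first visit. Covering in space and time, we obtain
$$\sum_{n\in J}P\{|S_n-x|\le s\rho\}\le C(d,s,t)\,U(l,\rho)\tag{2.2}$$
for every $x\in R^d$ and every interval $J\subset[0,\infty)$ of length at most $tl$.

Fix an integer $r\ge1$ and a compactly supported $C^2$ function $w:R^d\to[0,1]$. Let $\varphi$ be the continuous function that vanishes outside $(0,3)$, equals 1 on $[1,2]$, and is linear on $[0,1]$ and $[2,3]$. For $k\ge1$ put
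$$n_k=r4^k,\qquad I_k=(r4^k,(r+3)4^k),\qquad\beta_k=\gamma_{n_k},\qquad g_k=U(4^k,\beta_k).$$
For $a\in R^d$ define
$$W_{k,n}(a)=\frac{\varphi(4^{-k}n-r)}{g_k}\,w\Big(\frac{S_n}{\beta_k}-a\Big),\qquad H_k(a)=\sum_{n\in I_k}W_{k,n}(a),\qquad F_k(a)=EH_k(a).$$
Below, $C$ denotes constants that may depend on the law of $\xi_1$, the norming, $r$ and $w$. They do not depend on $a$ or on any time or block index.

LEMMA 2.2. (a) *The functions $F_k$ and their derivatives of orders one and two are bounded by $C$.*

(b) *$EH_k(a)^2\le CF_k(a)$ and $F_k(a)\le CP\{H_k(a)>0\}$.*

(c) *For $n\le n_k$,*
$$|E\{H_k(a)\mid\mathcal F_n\}-F_k(a-S_n/\beta_k)|\le Cn4^{-k}\quad\text{a.s.}$$

PROOF. Part (a) follows from (2.2), since $w$ and its derivatives are bounded and compactly supported.

The Markov property and (2.2) give
$$E\Big\{\sum_{l\ge n}W_{k,l}(a)\Bigm|\mathcal F_n\Big\}\le C.\tag{2.3}$$
Since $H_k^2\le2\sum_nW_{k,n}\sum_{l\ge n}W_{k,l}$, this proves the first inequality in (b). The second follows by applying (2.3) at the first $n$ with $W_{k,n}(a)>0$.

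For (c), the conditional expectation is the value at $a'=a-S_n/\beta_k$ of
$$g_k^{-1}\sum_{l\ge0}\varphi(4^{-k}(l+n)-r)\,Ew(S_l/\beta_k-a').$$
Replacing $l+n$ by $l$ turns this into $F_k(a')$. The replacement changes $\varphi$ by at most $n4^{-k}$, and only for $l\le(r+3)4^k$. Now apply (2.2). $\square$

2.3. *Linear projections at different scales.* We recall the Hoeffding expansion [Hoeffding (1948), Efron and Stein (1981)]. A square integrable symmetric function $f$ of $\xi_1,\ldots,\xi_N$ can be written as
$$f=Ef+\sum_{p=1}^N\ \sum_{i_1<\cdots<i_p\le N}f^{(p)}(\xi_{i_1},\ldots,\xi_{i_p}),$$
where each $f^{(p)}$ is symmetric and integrates to zero in each argument. The terms are orthogonal, and conditioning on $\mathcal F_n$ deletes those with $i_p>n$. Consequently
$$R_n=E\{f\mid\mathcal F_n\}-Ef-\sum_{i\le n}f^{(1)}(\xi_i),\qquad n\le N,$$
is a martingale. Since $\binom np/\binom Np\le(n/N)^p$, we have
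$$N\,Ef^{(1)}(\xi_1)^2\le\operatorname{Var}f,\qquad ER_n^2\le(n/N)^2\operatorname{Var}f.\tag{2.4}$$
Estimates of this kind underlie the calculation of the maximal correlation of partial sums by Dembo, Kagan and Shepp (2001).

Fix $a$ and suppress it from the notation. For $n\in I_k$, let $f_{k,n}$ be any symmetric function of $\xi_1,\ldots,\xi_n$ with $|f_{k,n}|\le W_{k,n}$. Put
$$G_k=\sum_{n\in I_k}f_{k,n},\qquad M_{k,n}=E\{G_k\mid\mathcal F_n\}-EG_k,\qquad h_k(\xi_1)=M_{k,1}.$$
We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the inner product and norm in $L^2$ of the law of $\xi_1$.

LEMMA 2.3. *We have $4^k\|h_k\|^2\le CF_k$ and, for $j<k$,*
$$4^j|\langle h_j,h_k\rangle|\le\sum_{n\in I_j}E\{W_{j,n}|M_{k,n}|\}+C4^{j-k}(F_j+F_k).\tag{2.5}$$

PROOF. Apply (2.4) with $N=n_k$ and $f=E\{G_k\mid\mathcal F_{n_k}\}$. This function is symmetric, its linear kernel is $h_k$, and $\operatorname{Var}f\le EH_k^2\le CF_k$. This gives the first assertion.

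Let $m=(r+3)4^j$, so that $m\le n_k$ and $m/n_k\le4\cdot4^{j-k}$. Using $Eh_k(\xi_1)=0$, the symmetry of $f_{j,n}$ and the martingale property of $R_n$, we get
$$\begin{aligned}\langle h_j,h_k\rangle&=\sum_{n\in I_j}E\{f_{j,n}h_k(\xi_1)\}=\sum_{n\in I_j}\frac1nE\Big\{f_{j,n}\sum_{i\le n}h_k(\xi_i)\Big\}\\&=\sum_{n\in I_j}\frac1nE\{f_{j,n}M_{k,n}\}-E\Big\{R_m\sum_{n\in I_j}\frac{f_{j,n}}n\Big\}.\end{aligned}$$
Every $n\in I_j$ exceeds $4^j$. By (2.4) and Lemma 2.2(b), the last expectation is at most
$$4^{-j}(ER_m^2)^{1/2}(EH_j^2)^{1/2}\le C4^{-j}4^{j-k}\sqrt{F_jF_k}$$
in absolute value. This proves (2.5). $\square$

2.4. *The dichotomy.* The central estimate is a gradient bound for the partial sums of the series $\sum_kF_k(a)$.

LEMMA 2.4. *Let Conditions* A–C *hold and let $V=R^d$. For each $\rho>0$ there is $C_\rho$ such that, for all $|a|\le\rho$ and $N\ge1$,*
$$\sum_{k\le N}|\nabla F_k(a)|\le C_\rho\Big(1+\sum_{k\le N}F_k(a)\Big).\tag{2.6}$$
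*Consequently $\sum_kF_k(a)$ converges either for all $a$ or for none.*

PROOF. In this proof constants may also depend on $\rho$. Write
$$F_k=F_k(a),\qquad D_k=|\nabla F_k(a)|,\qquad F=\sum_{k\le N}F_k,\qquad D=\sum_{k\le N}D_k.$$
With $\theta=\max(4^{-\kappa},1/2)<1$, Conditions B and C give
$$\beta_k\le C2^k,\qquad1/\beta_k\le C\theta^k,\qquad\beta_j/\beta_k\le C\theta^{k-j}\quad(j<k).\tag{2.7}$$
We use Lemma 2.3 with $f_{k,n}=W_{k,n}$ and put $v_k=\beta_kh_k$.

(i) We first bound signed sums of the $v_k$. Let $j<k$. If $W_{j,n}>0$, then $|S_n|\le C\beta_j$ and $n\le(r+3)4^j$. Lemma 2.2(a), (c) and Taylor's formula then give
$$|M_{k,n}|\le C\Big(\frac{\beta_j}{\beta_k}D_k+\frac{\beta_j^2}{\beta_k^2}+4^{j-k}\Big).$$
Insert this in (2.5), multiply by $\beta_j\beta_k4^{-j}$ and use (2.7):
$$\begin{aligned}|\langle v_j,v_k\rangle|&\le C\frac{\beta_j^2}{4^j}F_j\Big(D_k+\frac{\beta_j}{\beta_k}\Big)+C\frac{\beta_j\beta_k}{4^k}(F_j+F_k)\\&\le CF_jD_k+C\theta^{k-j}(F_j+F_k).\end{aligned}$$
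Also $\|v_k\|^2\le CF_k$. Therefore, for any signs $s_k=\pm1$,
$$\Big\|\sum_{k\le N}s_kv_k\Big\|^2\le CF(D+1).\tag{2.8}$$

(ii) Next we recover the gradient from the steps below a fixed level. Since $V=R^d$, there is $u$ for which $\Sigma_u=E\{XX^{\mathsf T}\mid|X|\le u\}$ is defined and invertible. The bounded functions
$$\zeta_i(x)=\frac{(\Sigma_u^{-1}x)_i\,1_{\{|x|\le u\}}}{P\{|X|\le u\}},\qquad i=1,\ldots,d,\tag{2.9}$$
have the property that $E\{\zeta_i(X)X\}$ is the $i$th coordinate vector.

Lemma 2.2(c) with $n=1$ and Taylor's formula show that, on $\{|X_1|\le u\}$,
$$|v_k(\xi_1)+X_1\cdot\nabla F_k(a)|\le C(\beta_k^{-1}+\beta_k4^{-k})\le C\theta^k.$$
Hence $|\langle v_k,\zeta_i\rangle+\partial_iF_k(a)|\le C\theta^k$. Choose $s_k$ opposite in sign to $\partial_iF_k(a)$. Then (2.8) and the Cauchy–Schwarz inequality give
$$\sum_{k\le N}|\partial_iF_k(a)|\le C+\Big\langle\sum_{k\le N}s_kv_k,\zeta_i\Big\rangle\le C+C\sqrt{F(D+1)}.$$

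(iii) Summing over $i$ gives $D+1\le C+C\sqrt{F(D+1)}$. As $D$ is finite, (2.6) follows.

By (2.6), the functions $\log(1+\sum_{k\le N}F_k(a))$ are Lipschitz on each ball, uniformly in $N$. This proves the last assertion. $\square$

We can now prove the first main result.

THEOREM 2.1. *Let Conditions* A–C *hold. Then, for every step distribution in $R^d$, either $\Lambda=\varnothing$ or $\Lambda=V$. In particular, either $|S_n|/\sqrt n\to\infty$ a.s., or a.s. every point of $V$ is a limit point of $S_n/\sqrt n$.*

PROOF. The case $V=\{0\}$ is trivial. Otherwise we work in $V$, so we may assume that $V=R^d$. Let $b\in\Lambda$, $b'\in R^d$ and $0<\varepsilon<1$.

By Condition A there is an integer $R\geq1$ such that, for all $r\ge R$, $k\ge1$ and $n\in I_k$,
$$\max\Big(\Big|\frac{\gamma_n}{\beta_k}-1\Big|,\Big|\frac{\beta_k}{\gamma_n}-1\Big|\Big)\le\frac{\varepsilon}{|b|+|b'|+4}.\tag{2.10}$$
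Every large $n$ lies in $[(r+1)4^k,(r+2)4^k]$ for some $k\geq1$ and some $r\in\{R,\ldots,4R+2\}$. Since $b\in\Lambda$, the Borel–Cantelli lemma yields one such $r$ for which the events
$$A_k=\{|S_n/\gamma_n-b|<\varepsilon\text{ for some }n\in[(r+1)4^k,(r+2)4^k]\}$$
satisfy $\sum_kP(A_k)=\infty$. Fix this $r$. Choose $w$ equal to 1 for $|x|\le3\varepsilon$ and equal to 0 for $|x|\ge4\varepsilon$.

At the first time $\tau$ that realizes $A_k$, we have $|S_\tau/\beta_k-b|<2\varepsilon$ by (2.10). During the next $4^k/2$ steps the factor $\varphi$ is at least $1/2$. The strong Markov property and (2.2) give
$$F_k(b)\ge P(A_k)\,\frac{U(4^k/2,\varepsilon\beta_k)}{2g_k}\ge cP(A_k),$$
with $c>0$ independent of $k$. Thus $\sum_kF_k(b)=\infty$.

Lemma 2.4 now gives $\sum_kF_k(b')=\infty$, and Lemma 2.2(b) gives $\sum_kP\{H_k(b')>0\}=\infty$. If $H_k(b')>0$, then $|S_n/\gamma_n-b'|<5\varepsilon$ for some $n\in I_k$, again by (2.10). Moreover $I_k\subset[4^l,4^{l+2})$ with $l=k+\lfloor\log_4r\rfloor$. Therefore $\sum_l\pi_l(b',5\varepsilon)=\infty$.

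By Lemma 2.1, $b'$ is within $5\varepsilon$ of $\Lambda$. Since $\varepsilon$ is arbitrary and $\Lambda$ is closed, $b'\in\Lambda$. $\square$

2.5. *Adjoining a square integrable component.* In weak limit theorems for max–sum processes, conditioning on the maximum leaves the Gaussian part unchanged. The second main result is an almost sure counterpart of this fact. The returns of an arbitrary walk cannot force a component with finite variance away from its natural scale.

THEOREM 2.2. *Let $(X_n,Z_n)$ be i.i.d. in $R^d\times R^{d'}$, with $EZ_1=0$ and $E|Z_1|^2<\infty$. Put $T_n=Z_1+\cdots+Z_n$. If the limit set of $S_n/\sqrt n$ is nonempty, then the limit set of $(S_n,T_n)/\sqrt n$ is the linear span of the support of $(X_1,Z_1)$.*

PROOF. By Theorem 2.1 it suffices to show that the joint limit set is nonempty. By induction we may take $d'=1$. If $X=0$ a.s., the assertion follows from Chebyshev's inequality and Lemma 2.1. Otherwise we may assume that $V=R^d$.

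Theorem 2.1 gives $0\in\Lambda$, and its proof provides $r$ and $w$ with $\sum_kF_k(0)=\infty$. Here $\beta_k=\sqrt r\,2^k$. Let $\psi(z)=\max(-1,\min(z,1))$ and define
$$\Phi_k(a,z)=\sum_{n\in I_k}E\{W_{k,n}(a)\psi(z+T_n/\beta_k)\}.$$
We apply Lemma 2.3 with $a=0$ and $f_{k,n}=W_{k,n}\psi(T_n/\beta_k)$. Put
$$v_k=\beta_kh_k,\qquad F_k=F_k(0),\qquad D_k=|\nabla_a\Phi_k(0,0)|,\qquad Q_k=\sum_{n\in I_k}E\{W_{k,n}|T_n|/\beta_k\}.$$
Let $F$, $D$ and $Q$ be the sums of $F_k$, $D_k$ and $Q_k$ over $k\le N$. Let $\Delta$ be the maximum of $\|\sum_{k\le N}s_kv_k\|$ over all choices of signs.

(i) The proof of Lemma 2.2 applies to $\Phi_k$, because $|\psi|\le1$. It shows that the derivatives of $\Phi_k$ in $a$ up to order two are bounded, and that for $n\le n_k$,
$$|E\{G_k\mid\mathcal F_n\}-\Phi_k(-S_n/\beta_k,T_n/\beta_k)|\le Cn4^{-k}.$$
Since $\psi$ is Lipschitz, $|\Phi_k(a,z)-\Phi_k(a,0)|\le|z|F_k(a)\le|z|(F_k+C|a|)$. Therefore
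$$\Big|M_{k,n}+\frac{S_n}{\beta_k}\cdot\nabla_a\Phi_k(0,0)\Big|\le\frac{|T_n|}{\beta_k}\Big(F_k+C\frac{|S_n|}{\beta_k}\Big)+C\frac{|S_n|^2+n}{4^k}.\tag{2.11}$$
On $\{W_{j,n}>0\}$ we have $|S_n|\le C2^j$ and $n\le C4^j$. Thus (2.5) and (2.11) give, for $j<k$,
$$|\langle v_j,v_k\rangle|\le C\big(F_jD_k+Q_jF_k+2^{j-k}(Q_j+F_j+F_k)\big).$$
Together with $\|v_k\|^2\le CF_k$, this yields
$$\Delta^2\le C(F+1)(D+Q+1).\tag{2.12}$$

(ii) Take $n=1$ in (2.11) and test against the functions (2.9). Since $E|Z_1|<\infty$,
$$|\langle v_k,\zeta_i\rangle+\partial_{a_i}\Phi_k(0,0)|\le C(F_k+2^{-k}).$$
Choosing signs as before, we get $D\le C(\Delta+F+1)$.

Next test against $Z_1$. By $EZ_1=0$ and symmetry,
$$\langle v_k,Z_1\rangle=\sum_{n\in I_k}\frac{\beta_k^2}nE\Big\{W_{k,n}\frac{T_n}{\beta_k}\psi\Big(\frac{T_n}{\beta_k}\Big)\Big\}\ge\tfrac14(Q_k-F_k).$$
Here we used $\beta_k^2/n\ge1/4$ and $z\psi(z)\ge\max(0,|z|-1)$. Since $EZ_1^2<\infty$, it follows that $Q\le F+C\Delta$.

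(iii) Inequality (2.12) now becomes $\Delta^2\le C(F+1)(\Delta+F+1)$. Hence $\Delta\le C(F+1)$, and $Q\le C_0(F+1)$ with $C_0>0$ independent of $N$. Put
$$\tilde H_k=\sum_{n\in I_k}W_{k,n}1_{\{|T_n|\le2C_0\beta_k\}}.$$
Then
$$\sum_{k\le N}E\tilde H_k\ge F-\frac{Q}{2C_0}\ge\frac{F-1}2\to\infty\qquad\text{as }N\to\infty.$$
Applying (2.3) at the first nonzero term of $\tilde H_k$ gives $E\tilde H_k\le CP\{\tilde H_k>0\}$. On the event $\{\tilde H_k>0\}$, the sequence $(S_n,T_n)/\sqrt n$ visits a fixed ball during $I_k$. Lemma 2.1, applied to the joint walk, completes the proof. $\square$

**3. Normings beyond the square root order.** In this section Conditions A and B hold and Condition C fails. We build a walk in which the steps of the largest level seen so far keep $S_n/\gamma_n$ far away, except for a possible cancellation at one renewal time.

3.1. *The step distribution.* Let $\Gamma\subseteq R^d$ be closed. If $\Gamma\ne\varnothing$, take a sequence $c_0,c_1,\ldots$ of points of $\Gamma$ that is dense in $\Gamma$, with repetitions allowed. Put $b_m=c_i$ when $m$ is an odd multiple of $2^i$. Then
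$$\sum_{m:\,b_m=c_i}\frac1m=\infty\qquad\text{for every }i.\tag{3.1}$$
If $\Gamma=\varnothing$, take any $b_m$ with $|b_m|=m$. In both cases choose unit vectors $e_m$ with $b_m=|b_m|e_m$. Write $\gamma(t)=\gamma_{\lceil t\rceil}$.

The distribution consists of atoms arranged in levels $m=2,3,\ldots$. Level 2 consists of the $2d$ signed coordinate vectors. Put $t_2=100$.

Suppose that $m\ge3$ and that the lower levels and $t_{m-1}$ have been chosen. Let $u_m$ be the largest norm of an atom of level less than $m$, and put $p_m=(\log m)/t_{m-1}$. Choose an integer $N_m$ such that, with $t_m=N_m/p_m$,
$$N_m\ge m^4,\qquad\gamma(t_m)\ge m^2u_m\sqrt{t_m}.\tag{3.2}$$
This is possible because $\gamma(t)/\sqrt t$ is unbounded and, by Condition A, remains unbounded along the multiples of $1/p_m$. Put
$$y_m=|b_m|\gamma(t_m),\qquad a_m=2t_m(u_m+y_m)+m\max_{n\le2t_m}\gamma_n.\tag{3.3}$$

Level $m$ has two atoms:

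- the *up step* $a_me_m$, with probability $p_m$;
- the *down step* $-(N_ma_m-y_m)e_m$, with probability $q_m=p_ma_m/(N_ma_m-y_m)$.

Both atoms have norm greater than $u_m$, and together they contribute zero to the mean. Since $y_m\le a_m/2$, we have $1\le N_mq_m/p_m\le2$.

Also $t_m/t_{m-1}=N_m/\log m\ge m^3$. Hence the levels $m\ge3$ have total mass less than $1/2$. The remaining mass is divided equally among the atoms of level 2, so $V=R^d$.

The mass $\bar p_m=\sum_{l>m}(p_l+q_l)$ above level $m$ satisfies
$$\bar p_mt_m\le\Big(1+\frac2{(m+1)^4}\Big)\log(m+1)+\sum_{l\ge m+2}\frac{2\log l}{(l-1)^3}\le\log m+C.\tag{3.4}$$

3.2. *The limit set.* The third main result shows that Condition C cannot be weakened in Theorem 2.1.

THEOREM 3.1. *Let Conditions* A *and* B *hold and let $\sup_n\gamma_n/\sqrt n=\infty$. For every closed set $\Gamma\subseteq R^d$ there is a random walk with $V=R^d$ and $\Lambda=\Gamma$.*

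PROOF. We use the distribution just constructed. For a given $m\ge3$, let $Y_n$ be the sum of those among the first $n$ steps that have level less than $m$. Let $\nu_n^+$ and $\nu_n^-$ count the up and down steps of level $m$ among the first $n$ steps. Let $\Omega_m$ be the event that
$$\max_{n\le2t_m}|\nu_n^+-np_m|\le\frac{N_m}m,\qquad\max_{n\le2t_m}|Y_n|\le\frac{\gamma(t_m)}m,\tag{3.5}$$
and that a step of level greater than $m$ occurs by time $3t_m/2$.

The walk $Y_n$ is centered and its steps are bounded by $u_m$. By Kolmogorov's inequality and (3.2), each inequality in (3.5) fails with probability at most $2m^{-2}$. The last requirement fails with probability at most $\exp(-p_{m+1}(3t_m/2-1))$. Thus
$$P(\Omega_m^c)\le Cm^{-3/2},\tag{3.6}$$
and a.s. $\Omega_m$ occurs for all large $m$.

(i) We show that $\Lambda\subseteq\Gamma$. Let $m=m(n)$ be the highest level among the first $n$ steps. Then $m(n)\to\infty$ a.s. On $\Omega_m$ we have $n\le3t_m/2$ and
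$$S_n=Y_n+\big((\nu_n^+-N_m\nu_n^-)a_m+\nu_n^-y_m\big)e_m.\tag{3.7}$$

If $\nu_n^+\ne N_m\nu_n^-$, then (3.3) gives $|S_n|\ge a_m-n(u_m+y_m)\ge m\gamma_n$.

If $\nu_n^+=N_m\nu_n^-$, then $\nu_n^-\ge1$, since a step of level $m$ has occurred. By (3.5), $\nu_n^+\le(3/2+1/m)N_m<2N_m$. Hence $\nu_n^-=1$ and $\nu_n^+=N_m$. Now (3.5) and (3.7) give
$$\Big|\frac n{t_m}-1\Big|\le\frac1m,\qquad\Big|\frac{S_n}{\gamma(t_m)}-b_m\Big|\le\frac1m.\tag{3.8}$$

By Condition A, every finite limit point of $S_n/\gamma_n$ is therefore a subsequential limit of $b_m$. This proves the inclusion and settles the case $\Gamma=\varnothing$.

(ii) We show that $\Gamma\subseteq\Lambda$. Stop the walk and its maximal step at the renewal time $\tau_m=\min(n:\nu_n^+=N_m)$. Consider the event
$$E_m=\Big\{\max_{i\le\tau_m}|X_i|\le u_{m+1},\ \nu_{\tau_m}^-=1\Big\}.$$

The steps of level at least $m$ form an i.i.d. sequence. For $E_m$ to occur, the first $N_m+1$ of them must have maximal norm at most $u_{m+1}$. Conditionally on this, they are i.i.d. up and down steps of level $m$. Exactly one of them, and not the last, must then be a down step. Hence
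$$\begin{aligned}P(E_m)&=\Big(\frac{p_m+q_m}{p_m+q_m+\bar p_m}\Big)^{N_m+1}\frac{N_mq_mp_m^{N_m}}{(p_m+q_m)^{N_m+1}}\\&=\frac{N_mq_m}{p_m}\Big(1+\frac{q_m+\bar p_m}{p_m}\Big)^{-N_m-1}\\&\ge\exp\big(-4-(1+N_m^{-1})\bar p_mt_m\big)\ge\frac cm,\end{aligned}\tag{3.9}$$
where the last inequality uses (3.2) and (3.4), and $c>0$.

On $\Omega_m$ we have $\tau_m\le2t_m$ by (3.5). Thus on $E_m\cap\Omega_m$, relations (3.7) and (3.8) hold with $n=\tau_m$. By (3.6) and (3.9), this event has probability at least $c/(2m)$ for large $m$.

Each interval $[2t_m/3,4t_m/3]$ meets at most two of the blocks $[4^k,4^{k+1})$, and no block meets two such intervals. It follows from (3.1) and Condition A that $\sum_k\pi_k(c_i,\varepsilon)=\infty$ for every $i$ and every $\varepsilon>0$. By Lemma 2.1, the closed set $\Lambda$ contains all the $c_i$, and hence contains $\Gamma$. $\square$

**4. Consequences and remarks.** We record what the theorems give in some particular situations.

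4.1. *The classification.* Under Conditions A and B, the dichotomy of Theorem 2.1 holds for all walks if and only if Condition C holds.

In particular, let $V=R^d$ and $\gamma_n=n^\alpha$. For $0<\alpha\le1/2$, the limit set can only be $\varnothing$ or $R^d$. For $\alpha>1/2$ it can be any closed set. The latter is already true for $\gamma_n\sim\sqrt{n\log\log\log n}$, a norming under which every centered walk with finite variance and $V=R^d$ is still dense.

For a real walk that is not identically zero, the set of limit points of $S_n/\sqrt n$ in the extended line is one of
$$\{+\infty\},\qquad\{-\infty\},\qquad\{-\infty,+\infty\},\qquad[-\infty,+\infty].$$

4.2. *A zero–infinity law and a series test.* Under Conditions A–C, Theorem 2.1 shows that $\liminf_n|S_n|/\gamma_n$ is a.s. $0$ or a.s. $\infty$. If only Condition C fails, Theorem 3.1 shows that every value in $[0,\infty]$ is possible.

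Under Conditions A–C a single series decides between the two alternatives:
$$\Lambda=V\quad\Longleftrightarrow\quad\sum_{n\ge1}\frac{P\{|S_n|\le\gamma_n\}}{\sum_{l=0}^nP\{|S_l|\le\gamma_n\}}=\infty.\tag{4.1}$$

To prove this, put $U_k=U(4^k,\gamma_{4^k})$. Let $m_k$ be the sum of the numerators in (4.1) over $n\in[4^k,4^{k+1})$. By Condition A and (2.2), the denominators in this block, and also $U_{k+1}$, are comparable to $U_k$. So the series in (4.1) diverges if and only if $\sum_km_k/U_k$ does.

Stopping at the first visit and using (2.2), we obtain, for a sufficiently small fixed $\varepsilon>0$,
$$m_k\le CU_k\pi_k(0,2),\qquad m_k+m_{k+1}\ge\pi_k(0,\varepsilon)U(4^k,\varepsilon\gamma_{4^k})\ge cU_k\pi_k(0,\varepsilon).$$
Now (4.1) follows from Lemma 2.1 and Theorem 2.1.

4.3. *The role of the small steps.* Under the moment assumptions of Theorem 2.2, $S_n/\sqrt n$ has a finite limit point if and only if $(S_n+T_n)/\sqrt n$ has one. Indeed, the theorem applies both to $(X_n,Z_n)$ and to $(X_n+Z_n,-Z_n)$.

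Suppose that two step distributions agree on $\{|x|>u\}$ and have the same truncated mean $E\{X1_{\{|X|\le u\}}\}$. They can be coupled so that the difference of the steps is bounded and centered. Thus, for any $u$, the existence of finite limit points of $S_n/\sqrt n$ is determined by the distribution above $u$ and the truncated mean.

4.4. *Lévy processes.* Let $S_t$, $t\ge0$, be a Lévy process, and let $\Lambda$ be the limit set of its integer skeleton under the norming $\sqrt n$. If $b\notin\Lambda$, then Lemma 2.1 gives $\sum_k\pi_k(b,2\varepsilon)<\infty$ for some $\varepsilon>0$.

Stop at the first entrance of $S_t/\sqrt t$ into the $\varepsilon$-ball around $b$ during $[4^k,4^{k+1})$. For large $k$, the normed process lies in the $2\varepsilon$-ball at the next integer time with conditional probability at least $1/2$. So the entrance probability is at most $2\pi_k(b,2\varepsilon)+2\pi_{k+1}(b,2\varepsilon)$, which is summable.

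Countably many such balls cover the complement of $\Lambda$. Hence the set of finite limit points of $S_t/\sqrt t$ as $t\to\infty$ is a.s. equal to $\Lambda$, and the dichotomy holds in continuous time as well.
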